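\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\Exp}{\mathbb{E}}
\newcommand{\ZO}{\{0,1\}}
\newcommand{\Search}{\mathrm{Search}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\cyl}[1]{\|#1\|_{\mathrm{cyl}}}
\newcommand{\boxn}[1]{\|#1\|_{\square}}

\title{Random CNFs of Constant Width are Hard for\\
Multiparty Communication and Polynomial Threshold Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
    For every number of players and every large enough constant $\Delta$, we show that finding a
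    falsified clause in a random unsatisfiable $\Delta$-CNF with $n$ variables and $\Theta(2^{\Delta}n)$
    clauses takes $\Omega(n)$ bits of deterministic number-on-forehead communication, under every
    balanced partition of the variables. For every fixed $k$, the same argument gives a
    $2^{\Omega(n/\log n)}$ lower bound on the length of tree-like semantic refutations of such formulas
    by polynomial inequalities of degree $k$.
\end{abstract}

\section{Introduction}

We consider the falsified clause search problem of \cite{LNNW95} in the \emph{number-on-forehead} (NOF)
model of \cite{CFL83}.

\begin{definition}
    Let $\varphi = C_1 \wedge \dots \wedge C_m$ be an unsatisfiable CNF whose variables are partitioned
    as $[n] = X_1 \sqcup \dots \sqcup X_t$. In the $t$-party problem $\Search_{\varphi}$ the players
    write on a shared blackboard, and:
    \begin{itemize}[itemindent = 1cm, itemsep = 0cm, topsep = 0.1cm]
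        \item[\textit{input:}] an assignment $x \in \ZO^n$, of which player $a$ sees all bits outside
            $X_a$;
        \item[\textit{output:}] an index $i$, determined by the transcript, such that $x$ falsifies
            $C_i$.
    \end{itemize}
    The partition is \emph{balanced} if $|X_a| \ge n/(2t)$ for every $a$.
\end{definition}

For $t = 2$ this is the usual two-party problem. We have two reasons to look at larger $t$.

\paragraph{Proof complexity.} The threshold system $\Th(k)$ of Beame, Pitassi and Segerlind \cite{BPS07}
reasons with inequalities $p \ge 0$, where $p$ is a real polynomial of degree at most $k$. Each line is a
clause of $\varphi$, written as a linear inequality, or is implied over $\ZO^n$ by at most two earlier
lines. A refutation ends with $-1 \ge 0$. Neither the coefficients nor the form of the inferences are
restricted, so $\Th(1)$ contains Cutting Planes and $\Th(2)$ contains the Lov\'asz--Schrijver systems. A
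monomial of degree $k$ is fully visible to one of $k + 1$ players, and for this reason $(k+1)$-party
communication is the standard route to lower bounds for $\Th(k)$.

\paragraph{Communication complexity.} The usual form of that route evaluates each inequality by a
\emph{randomized} protocol \cite{Nisan93, IPU94, BPS07}. It cannot work for a formula in which every
assignment falsifies a constant fraction of the clauses, because the players can then sample a clause and
check it. Random CNFs of constant width are such formulas. As pointed out in \cite{dREGR26}, a lower bound
for them has to come from a method that distinguishes deterministic from randomized communication.

\subsection{Random CNF}

\begin{definition}
    A formula $\bm{\varphi} \sim \mathfrak{F}(m, n, \Delta)$ consists of $m$ independent clauses, each
    uniform among the $2^{\Delta}\binom{n}{\Delta}$ clauses with $\Delta$ distinct variables from $[n]$.
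\end{definition}

If $m \ge 0.7 \cdot 2^{\Delta} n$, the expected number of satisfying assignments is at most
$(2e^{-0.7})^n$, so $\bm{\varphi}$ is unsatisfiable except with exponentially small probability. Since the
work of Chv\'atal and Szemer\'edi \cite{CS88} on resolution, these formulas have been the main candidates
for hardness in all proof systems; see also Feige's hypothesis \cite{Feige02}. Constant $\Delta$ is the
case of greatest interest.

The communication approach to random CNFs has so far used two players and width $\Omega(\log n)$. This is
the setting of the Cutting Planes lower bounds \cite{HP17, FPPR22, Sok24}, and of the $\Omega(n)$ bound on
randomized communication by Riazanov, Sofronova, Sokolov and Yuan \cite{RSSY25}, which is our starting
point. For deterministic protocols we remove both restrictions.

\begin{theorem}
    \label{th:main}
    There is an absolute constant $c$ with the following property. Let $t \ge 2$,
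    \[
        c\, t\, 2^t \le \Delta \le 2^{-ct} n
        \qquad\text{and}\qquad
        0.7 \cdot 2^{\Delta} n \le m \le 2^{(1 + 1/(240t))\Delta}\, n .
    \]
    With probability $1 - O(n^{-1/2})$, the formula $\bm{\varphi} \sim \mathfrak{F}(m, n, \Delta)$ is
    unsatisfiable and, for every balanced partition, the deterministic $t$-party NOF complexity of
    $\Search_{\bm{\varphi}}$ is at least $2^{-ct} n$.
\end{theorem}

For constant $t$ the bound is optimal up to a constant factor. The proof applies equally to decision trees
that query polynomial inequalities, which gives our second theorem. The \emph{rank} of a refutation is the
length of its longest chain of inferences. Its \emph{space} is the largest number of lines that it keeps
in memory at once (see Section~\ref{sec:threshold}).

\begin{theorem}
    \label{th:threshold}
    Let $k \ge 1$, and let $\Delta$ and $m$ be as in Theorem~\ref{th:main} with $t = k + 1$. There is
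    $q = n / (2^{O(k)} \log n)$ such that, with probability $1 - O(n^{-1/2})$ over $\bm{\varphi} \sim
    \mathfrak{F}(m, n, \Delta)$:
    \begin{enumerate}[itemsep = 0cm]
        \item every tree-like $\Th(k)$ refutation of $\bm{\varphi}$ has length at least $2^{q}$;
        \item every dag-like $\Th(k)$ refutation of $\bm{\varphi}$ has rank at least $q$;
        \item every dag-like $\Th(k)$ refutation of $\bm{\varphi}$ of length $L$ and space $s$ has
            $s \log L \ge q$.
    \end{enumerate}
\end{theorem}

To our knowledge, no superpolynomial bound for tree-like $\Th(2)$, and no polynomial bound for three-party
NOF communication, was known for random CNFs of any width.

Some hypothesis on the width is needed. If $\Delta < t$, then every clause is seen by some player and
$O(t + \log m)$ bits suffice. Likewise, tree-like $\Th(\Delta)$ refutes every unsatisfiable $\Delta$-CNF in
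linear length, by summing the falsity polynomials of the clauses. The upper bound on $m$ in
Theorem~\ref{th:main} also has the right shape. Suppose that $t \le \Delta$ are constants, the parts have
equal size, and $m \ge 2^{(1 + 3/t)\Delta} n$. Then whp at least $2^{\Delta} n$ clauses avoid $X_1$ and are
unsatisfiable on their own, so the first player finds an answer alone.

Our results have limits. The width has to be a large constant, so $3$-CNFs are not covered. We do not bound
the length of unrestricted dag-like $\Th(k)$ refutations. Finally, we handle randomized protocols only when
their error is exponentially small, so Theorem~\ref{th:main} does not subsume the bounded-error theorem of
\cite{RSSY25}.

\subsection{Prior Results and Technique}

Lower bounds for tree-like $\Th(k)$ with $k \ge 2$ have been proved for lifted and otherwise specially
built formulas \cite{BPS07, LS09, CA08, BHP10, GP18}, and for the binary pigeonhole principle \cite{IR21}.
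These proofs go through randomized multiparty communication, in most cases by a reduction from set
disjointness, for which the best known bound is $\Omega(\sqrt{n})$ once $t \ge 3$ \cite{She14}. The
reductions use gadgets or symmetries that a random formula does not have, an obstacle discussed in
\cite{dREGJR26}. For random CNFs there are bounds for tree-like Lov\'asz--Schrijver proofs \cite{PS12},
which rely on the specific rules of that system. There are also recent dag-like bounds for systems that
reason with equations over a finite field \cite{Pang26, Con26}.

The closest work in method is that of de~Rezende, Engstr\"om, Ghannane and Risse \cite{dREGR26}, which
builds on the \emph{pseudo-measure} of de~Rezende, Potechin and Risse \cite{dRPR23}. A pseudo-measure is a
signed measure of total mass one that gives tiny mass to every leaf of a tree-like proof. They use one to
prove superpolynomial bounds for clique formulas in tree-like semantic systems, including $\Th(k)$ for very
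large $k$. They also ask whether the approach can give Cutting Planes lower bounds for random $O(1)$-CNFs.
Their analysis is a union bound over the possible leaves, so it needs far more formulas than proof lines.
Here there are only $2^{O(n \log n)}$ formulas, fewer than there are linear threshold functions.

We also construct a pseudo-measure, but we control it by a norm instead of by counting. The proof has four
steps.
\begin{enumerate}
    \item For each clause $C_i$ we choose a function $h_i$ such that $1 - h_i$ is the density of a
        distribution that satisfies $C_i$ and is uniform on small sets of variables. We expand
        $\prod_i (1 - h_i)$ and keep the products of at most $J$ factors. The result $w$ has mean one.
        Local distributions of this kind and truncated densities are familiar from lower bounds for convex
        hierarchies \cite{BGMT12, KMOW17, BHKKMP19}.
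    \item On an assignment that falsifies $C_i$, the terms of $w$ cancel in pairs. Only products of exactly
        $J$ factors remain.
    \item The main step shows that this top layer has exponentially small box norm. The box norm is the
        quantity produced by the Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{BNS92}; it
        evaluates a function at the $2^t$ corners of a random box. By expansion, a term contributes only
        if half of its clauses are used at two or more corners. Each such clause must be almost falsified
        by two assignments that are independent on one player's variables, which is very unlikely.
    \item It follows that $w$ has tiny mass on every leaf of a protocol, so there are many leaves. This is
        a form of the generalized discrepancy method \cite{She11, LS09, CA08}. A polynomial inequality is
        an exact linear combination of cylinder functions with small total weight, so no randomized
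        simulation is needed. Norms are used in a similar way against protocols with oracles in
        \cite{HHH23}.
\end{enumerate}
The argument tolerates only an error of about $1/\Exp|w|$, which is exponentially small. This is how it
coexists with the constant-cost randomized protocol.

\section{Notation and Tools}

Logarithms are binary, and expectations over assignments are uniform. We write $V_i \subseteq [n]$ for the
set of variables of $C_i$. The bipartite graph $G_{\varphi}$ joins each $i \in [m]$ to the elements of
$V_i$.

\begin{definition}
    For a CNF $\varphi$ with all $|V_i| = \Delta$, the graph $G_{\varphi}$ is an
    \emph{$(r, \Delta, (1 - \eta)\Delta)$-expander} if $|\bigcup_{i \in S} V_i| \ge (1 - \eta)\Delta|S|$
    for all $S \subseteq [m]$ with $|S| \le r$.
\end{definition}

A variable of $\bigcup_{i \in S} V_i$ is \emph{private in $S$} if it occurs in exactly one clause of $S$,
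and \emph{shared in $S$} otherwise. Let $\sigma_S(i)$ be the number of variables of $V_i$ that are shared
in $S$.

\begin{fact}
    \label{fc:shared}
    In an $(r, \Delta, (1 - \eta)\Delta)$-expander, $\sum_{i \in S} \sigma_S(i) \le 2\eta\Delta|S|$
    whenever $|S| \le r$.
\end{fact}
\begin{proof}
    A shared variable has at least two occurrences, so
    $|\bigcup_{i \in S} V_i| \le \Delta|S| - \frac12 \sum_{i \in S} \sigma_S(i)$.
\end{proof}

Fix a partition $[n] = X_1 \sqcup \dots \sqcup X_t$.

\begin{definition}[Cylinder norm, cf.\ \cite{LS09}]
    A \emph{cylinder function} is a product $\prod_{a \in [t]} \psi_a$, where $\psi_a\colon \ZO^n \to
    \mathbb{C}$ satisfies $|\psi_a| \le 1$ and does not depend on the variables in $X_a$. For
    $F\colon \ZO^n \to \mathbb{C}$, let $\cyl{F}$ be the infimum of $\sum_j |\alpha_j|$ over all finite
    representations $F = \sum_j \alpha_j \Psi_j$ with cylinder functions $\Psi_j$.
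\end{definition}

Cylinder functions are closed under products, so $\cyl{FF'} \le \cyl{F}\cyl{F'}$. The indicator of the set
of inputs that reach a given leaf of a deterministic NOF protocol is a cylinder function. So is the
indicator of a subcube.

\begin{definition}[Box norm]
    Let $\bm{y}^0, \bm{y}^1 \in \ZO^n$ be independent and uniform. For a \emph{corner} $u \in \ZO^t$, let
    $\bm{y}^u$ be the assignment that agrees with $\bm{y}^{u_a}$ on $X_a$ for each $a \in [t]$. For
    $H\colon \ZO^n \to \mathbb{R}$ put
    \[
        \boxn{H}^{2^t} = \Exp\Big[\prod_{u \in \ZO^t} H(\bm{y}^u)\Big].
    \]
\end{definition}

The next two lemmas are standard. Appendix~\ref{sec:tools} proves them in the form that we need.

\begin{lemma}[\cite{BNS92}]
    \label{lm:bns}
    For real $H$ and complex $F$ we have $|\Exp[HF]| \le \boxn{H}\cyl{F}$.
\end{lemma}

\begin{lemma}
    \label{lm:ptf}
    If $p$ is a real polynomial of degree at most $k$, where $1 \le k < t$, then the indicators of
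    $p \ge 0$ and of $p < 0$ have cylinder norm $n^{O(k)}$.
\end{lemma}

\section{Refuting Expanding CNFs}

Both theorems follow from a statement that involves no randomness and allows arbitrary signs of the
literals. Given a partition, put
\[
    \kappa_i = \min_{a \in [t]} |V_i \cap X_a| .
\]
Thus every player misses at least $\kappa_i$ variables of $C_i$.

\begin{theorem}
    \label{th:expander}
    Let $t \ge 2$ and $r \ge 2^t$ be integers, and let $0 < \eta < 1/35$ satisfy $\eta\Delta \ge 2^{t+2}$.
    Let $\varphi$ be a $\Delta$-CNF with $m$ clauses such that $G_{\varphi}$ is an
    $(r, \Delta, (1 - \eta)\Delta)$-expander. Fix a partition of the variables into $t$ parts, and suppose
    that
    \begin{equation}
        \label{eq:hyp}
        m \le 2^{(1 + \eta)\Delta}\, r
        \qquad\text{and}\qquad
        \sum_{i \in [m]} 2^{-\kappa_i} \le 2^{(1 - 35\eta)\Delta}\, r .
    \end{equation}
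    Let $F_1, \dots, F_m\colon \ZO^n \to \mathbb{C}$ satisfy $\sum_i F_i \equiv 1$, where each $F_i$
    vanishes on all assignments that satisfy $C_i$. Then
    \[
        \sum_{i \in [m]} \cyl{F_i} \ge 2^{d}, \qquad\text{where } d = \eta\Delta r / 4^t .
    \]
\end{theorem}

Sections~\ref{sec:derive} and~\ref{sec:threshold} deduce Theorems~\ref{th:main} and~\ref{th:threshold}.
Section~\ref{sec:measure} constructs the pseudo-measure, Section~\ref{sec:box} estimates its top layer, and
Section~\ref{sec:proof} completes the proof of Theorem~\ref{th:expander}.

\subsection{Deriving Theorem~\ref{th:main} from Theorem~\ref{th:expander}}
\label{sec:derive}

Random formulas meet the hypotheses for all balanced partitions at once.

\begin{lemma}
    \label{lm:random}
    Let $t, \Delta, m, n$ be as in Theorem~\ref{th:main}, with $c$ large enough. Put $\eta = 1/(120t)$ and
    $r = \lfloor 2^{-720t} n / (2\Delta) \rfloor$. With probability $1 - O(n^{-1/2})$, the formula
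    $\bm{\varphi} \sim \mathfrak{F}(m, n, \Delta)$ satisfies the hypotheses of Theorem~\ref{th:expander}
    for every balanced partition. Moreover, $d = \eta\Delta r/4^t \ge 2^{-730t} n$.
\end{lemma}

The proof is a union bound and appears in Appendix~\ref{sec:random}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
    Fix an unsatisfiable $\varphi$ as in Lemma~\ref{lm:random}, a balanced partition, and a protocol for
    $\Search_{\varphi}$ of cost $b$. Let $F_i$ be the indicator of the inputs on which it outputs $i$. Then
    $\sum_i F_i \equiv 1$, and $F_i$ vanishes wherever $C_i$ is satisfied. Each of the at most $2^b$ leaves
    contributes one cylinder function to one $F_i$. Hence $2^b \ge \sum_i \cyl{F_i} \ge 2^{d}$.
\end{proof}

\subsection{Deriving Theorem~\ref{th:threshold} from Theorem~\ref{th:expander}}
\label{sec:threshold}

Consider a refutation with $L$ lines. Let $M_0 = \varnothing$, and for $j \in [L]$ let $M_j$ consist of
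line $j$ and all earlier lines that are premises of some line after $j$. The space of the refutation is
$s = \max_j |M_j|$.

\begin{proof}[Proof of Theorem~\ref{th:threshold}]
    Fix $\varphi$ as in Lemma~\ref{lm:random} with $t = k + 1$, and any balanced partition. Suppose that a
    decision tree of depth $b$ solves $\Search_{\varphi}$ by querying inequalities of degree at most $k$.
    By Lemma~\ref{lm:ptf}, the indicator of each leaf has cylinder norm $n^{O(kb)}$. Let $F_i$ be the sum
    of the indicators of the leaves labelled $i$. Theorem~\ref{th:expander} gives
    $2^b n^{O(kb)} \ge 2^{d}$, so $b \ge n / (2^{O(k)} \log n)$.

    It remains to turn refutations into decision trees, which is standard \cite{IPU94, HN12}. A false line
    all of whose premises are true is a falsified clause, so it suffices to find such a line.
    \begin{enumerate}
        \item In a tree-like refutation, maintain a subtree $T$ whose root is false and such that every
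            premise of a line of $T$ is in $T$ or is true. Query a line that splits $T$ into two parts,
            each containing a constant fraction of $T$. If the line is false, keep the subtree rooted at
            it; otherwise delete that subtree. After $O(\log L)$ queries a single line remains.
        \item In general, start at the last line and move to a false premise for as long as there is one.
            The number of queries is at most twice the rank.
        \item All lines of $M_0$ are true and $M_L$ contains a false line. Binary search, with at most
            $s\lceil \log L \rceil$ queries, finds $j$ such that all lines of $M_{j-1}$ are true and $M_j$
            contains a false line. The only line of $M_j$ outside $M_{j-1}$ is line $j$, and its premises
            lie in $M_{j-1}$. \qedhere
    \end{enumerate}
\end{proof}

\subsection{The pseudo-measure}
\label{sec:measure}

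From now on we work under the hypotheses of Theorem~\ref{th:expander}. Put
\[
    \ell = \lfloor 4\eta\Delta \rfloor + 1
    \qquad\text{and}\qquad
    J = \lfloor r/2^t \rfloor .
\]
Then $4\eta\Delta < \ell \le 5\eta\Delta < \Delta$, and $J \ge 1$, and $r/2^{t+1} \le J \le r/2^t$.

Split each $V_i$ arbitrarily as $P_i \sqcup Q_i$ with $|P_i| = \ell$. Define
\[
    h_i(x) =
    \begin{cases}
        (-1)^{\text{number of literals of $C_i$ on $P_i$ that $x$ satisfies}}
            & \text{if $x$ falsifies all literals of $C_i$ on $Q_i$,}\\
        0 & \text{otherwise.}
    \end{cases}
\]
The function $h_i$ depends only on $V_i$, and it has three further properties.
\begin{enumerate}[label = (H\arabic*), itemsep = 0cm, leftmargin = 1.5cm]
    \item \label{h:one} If $x$ falsifies $C_i$, then $h_i(x) = 1$.
    \item \label{h:flip} Flipping any one variable of $P_i$ negates $h_i$.
    \item \label{h:abs} $|h_i|$ is the indicator of a subcube that fixes exactly the variables of $Q_i$.
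\end{enumerate}
For $S \subseteq [m]$ write $h_S = \prod_{i \in S} h_i$. The density of our pseudo-measure and its top
layers are
\[
    w = \sum_{S \subseteq [m],\ |S| \le J} (-1)^{|S|} h_S
    \qquad\text{and}\qquad
    H_i = \sum_{S \subseteq [m] \setminus \{i\},\ |S| = J} h_S .
\]

\begin{lemma}
    \label{lm:measure}
    We have $\Exp[w] = 1$. If $x$ falsifies $C_i$, then $w(x) = (-1)^J H_i(x)$.
\end{lemma}
\begin{proof}
    Let $1 \le |S| \le J$. By Fact~\ref{fc:shared}, some $i \in S$ has $\sigma_S(i) \le 2\eta\Delta < \ell$,
    so $P_i$ contains a variable that is private in $S$. By \ref{h:flip}, flipping it negates $h_S$, and
    hence $\Exp[h_S] = 0$. Only $S = \varnothing$ contributes to $\Exp[w]$.

    Now let $x$ falsify $C_i$. By \ref{h:one}, $h_{S \cup \{i\}}(x) = h_S(x)$ whenever $i \notin S$. So the
    terms of $S$ and $S \cup \{i\}$ cancel when $i \notin S$ and $|S| < J$. The sets left unpaired are
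    those of size $J$ that avoid $i$.
\end{proof}

\subsection{The top layer has small box norm}
\label{sec:box}

\begin{lemma}
    \label{lm:box}
    Let $\mathcal{S}$ be any family of $J$-element subsets of $[m]$, and let
    $H = \sum_{S \in \mathcal{S}} h_S$. Then $\boxn{H} \le 2^{-d}$.
\end{lemma}

\begin{proof}
    By the definition of the box norm,
    \begin{equation}
        \label{eq:expand}
        \boxn{H}^{2^t} = \sum_{(S_u)} \Exp\Big[\prod_{u \in \ZO^t} h_{S_u}(\bm{y}^u)\Big],
    \end{equation}
    where the sum is over all tuples that assign a set $S_u \in \mathcal{S}$ to each corner $u$. Given such
    a tuple, let
    \[
        S = \bigcup_u S_u, \qquad D = |S|, \qquad U_i = \{u : i \in S_u\} \quad\text{for } i \in S .
    \]
    The tuple is determined by $S$ and the sets $U_i$, and its term in \eqref{eq:expand} equals
    \[
        \tau = \Exp\Big[\prod_{i \in S} \prod_{u \in U_i} h_i(\bm{y}^u)\Big].
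    \]
    Since $J \le D \le 2^t J \le r$, Fact~\ref{fc:shared} applies to $S$. Let
    $R = \{i \in S : |U_i| \ge 2\}$ be the set of \emph{repeated} clauses.

    \begin{claim}
        \label{cl:half}
        If $\tau \ne 0$, then $|R| \ge D/2$.
    \end{claim}
    \begin{proof}
        Let $i \in S \setminus R$, say $U_i = \{u\}$. Suppose that $P_i$ contains a variable $j$ that is
        private in $S$, and let $j \in X_a$. The bit $\bm{y}^{u_a}_j$ affects only the factor
        $h_i(\bm{y}^u)$: no other clause of $S$ contains $j$, and clause $i$ is used at no other corner. By
        \ref{h:flip}, flipping this bit negates the product, so $\tau = 0$.

        Thus if $\tau \ne 0$, every $i \in S \setminus R$ has $\sigma_S(i) \ge \ell > 4\eta\Delta$.
        Fact~\ref{fc:shared} now gives $|S \setminus R| \le D/2$.
    \end{proof}

    \begin{claim}
        \label{cl:size}
        Let $\theta = 2^{-(1 - 14\eta)\Delta}$. Then $|\tau| \le \theta^{D} \prod_{i \in R} 2^{-\kappa_i}$.
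    \end{claim}
    \begin{proof}
        Let $Q_i'$ be the set of variables of $Q_i$ that are private in $S$, and put
        $e_i = \Delta - |Q_i'|$. Then $e_i \le \ell + \sigma_S(i)$, so
        \begin{equation}
            \label{eq:loss}
            \sum_{i \in S} e_i \le 5\eta\Delta D + 2\eta\Delta D = 7\eta\Delta D .
        \end{equation}
        The product inside $\tau$ has absolute value at most one. By \ref{h:abs}, it vanishes unless
        certain bits of $(\bm{y}^0, \bm{y}^1)$ take prescribed values. We count, for each $i \in S$, only
        the bits that belong to variables of $Q_i'$. These sets of bits are disjoint for different $i$.

        For every $j \in Q_i'$, at least one of $\bm{y}^0_j$ and $\bm{y}^1_j$ is prescribed. This gives
        $\Delta - e_i$ bits. If $i \in R$, then two corners in $U_i$ differ in some coordinate $a$, and both
        bits are prescribed for every $j \in Q_i' \cap X_a$. This gives at least
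        $|Q_i' \cap X_a| \ge \kappa_i - e_i$ further bits. By \eqref{eq:loss}, the total number of
        prescribed bits is at least
        \[
            \Delta D + \sum_{i \in R} \kappa_i - 2\sum_{i \in S} e_i
            \ge (1 - 14\eta)\Delta D + \sum_{i \in R} \kappa_i . \qedhere
        \]
    \end{proof}

    Claim~\ref{cl:size} saves a factor only for the repeated clauses. Claim~\ref{cl:half} lets us pass half
    of that saving to the others. Put $\lambda = 2^{18\eta\Delta}$. If $\tau \ne 0$, then
    $\lambda^{|R| - |S \setminus R|} \ge 1$. Therefore every tuple satisfies
    \[
        |\tau| \le \prod_{i \in S \setminus R} \frac{\theta}{\lambda} \cdot
                   \prod_{i \in R} \theta\lambda 2^{-\kappa_i}
               \le \prod_{i \in S} \theta\big(\lambda^{-1} + \lambda 2^{-\kappa_i}\big).
    \]
    Each $U_i$ can be chosen in at most $2^{2^t}$ ways. With
    $\alpha_i = 2^{2^t}\theta(\lambda^{-1} + \lambda 2^{-\kappa_i})$ and $A = \sum_{i \in [m]} \alpha_i$,
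    the tuples with a given value of $D$ contribute to \eqref{eq:expand} at most
    \[
        \sum_{|S| = D}\ \prod_{i \in S} \alpha_i \le \frac{A^D}{D!} \le \Big(\frac{eA}{D}\Big)^{D}.
    \]
    By \eqref{eq:hyp}, both $m/\lambda$ and $\lambda\sum_i 2^{-\kappa_i}$ are at most
    $2^{(1 - 17\eta)\Delta} r$. Hence $A \le 2^{2^t + 1 - 3\eta\Delta}\, r$. Using
    $D \ge J \ge r/2^{t+1}$ and $2^t + t + 5 \le 2^{t+2} \le \eta\Delta$, we get
    \[
        \frac{eA}{D} \le 2^{2^t + t + 4 - 3\eta\Delta} \le 2^{-2\eta\Delta - 1}.
    \]
    Summing over $D \ge J$ yields
    \[
        \boxn{H}^{2^t} \le 2 \cdot 2^{-(2\eta\Delta + 1)J} \le 2^{-2\eta\Delta J}
        \le 2^{-\eta\Delta r/2^t} = \big(2^{-d}\big)^{2^t}. \qedhere
    \]
\end{proof}

\subsection{Proof of Theorem~\ref{th:expander}}
\label{sec:proof}

\begin{proof}
    The function $F_i$ is supported on assignments that falsify $C_i$. By Lemma~\ref{lm:measure},
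    $wF_i = (-1)^J H_i F_i$. Lemmas~\ref{lm:bns} and~\ref{lm:box} then give
    \begin{equation}
        \label{eq:final}
        \Big|\Exp\Big[w \sum_i F_i\Big]\Big| \le \sum_i \big|\Exp[H_i F_i]\big|
        \le \sum_i \boxn{H_i}\cyl{F_i} \le 2^{-d} \sum_i \cyl{F_i}.
    \end{equation}
    Since $\sum_i F_i \equiv 1$, the left-hand side is $\Exp[w] = 1$.
\end{proof}

\paragraph{Small error.} The same proof shows that a randomized protocol whose error on every input is at
most $\varepsilon = 2^{-10 \cdot 2^t d}$ has cost $b \ge d - 1$. Indeed, \ref{h:abs} and \eqref{eq:loss}
give $\Exp|h_S| \le 2^{-(1 - 7\eta)\Delta|S|}$ for $|S| \le r$, and so
\[
    \Exp|w| \le \sum_{j \le J} \frac{(2^{8\eta\Delta} r)^j}{j!}
    \le \Big(\frac{e\, 2^{8\eta\Delta} r}{J}\Big)^{J} \le 2^{9\eta\Delta J} \le 2^{9 \cdot 2^t d}.
\]
Let $F_i(x)$ be the probability that the protocol outputs $i$ on $x$, multiplied by the indicator that $x$
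falsifies $C_i$. Then $\sum_i \cyl{F_i} \le 2^b$ and $|\sum_i F_i - 1| \le \varepsilon$. The left-hand side
of \eqref{eq:final} is at least $1 - \varepsilon\Exp|w| \ge 1/2$, and the claim follows.

\appendix

\section{Proof of Lemma~\ref{lm:random}}
\label{sec:random}

Put $\gamma = 2^{-720t} = 2^{-6/\eta}$, so that $r = \lfloor \gamma n/(2\Delta) \rfloor$.

\paragraph{Parameters.} Let $c$ be large. Since $\Delta \le 2^{-ct} n$, we have $r \ge 2^t$ and
$r \ge \gamma n/(4\Delta)$. Since $\Delta \ge c\,t\,2^t$, we have $\eta\Delta \ge 2^{t+2}$ and
\[
    n/r \le 4\Delta \cdot 2^{720t} \le 2^{\Delta/(240t)} = 2^{\eta\Delta/2}.
\]
Hence $m \le 2^{(1 + \eta/2)\Delta} n \le 2^{(1 + \eta)\Delta} r$, which is the first condition in
\eqref{eq:hyp}. Also
\[
    d = \frac{\eta\Delta r}{4^t} \ge \frac{2^{-720t}\, n}{480\, t\, 4^t} \ge 2^{-730t} n .
\]

\paragraph{Expansion.} Fix $S \subseteq [m]$ of size $s$, where $1 \le s \le r$, and put
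$z = 2\Delta s/n \le \gamma$. Reveal the $\Delta s$ variables of these clauses one at a time. Each is
uniform in a set of at least $n/2$ variables, so, given the past, it repeats an earlier variable with
probability at most $z$. If $S$ does not expand, there are more than $\eta\Delta s$ repeats. This has
probability at most $2^{\Delta s} z^{\eta\Delta s}$.

Since $m \le 4^{\Delta} n$, there are at most $(em/s)^s \le (2e\Delta 4^{\Delta}/z)^s$ choices of $S$. As
$\eta\Delta \ge 16$, we have
$z^{\eta\Delta - 1} \le \gamma^{2\eta\Delta/3} z^{\eta\Delta/4} = 2^{-4\Delta} z^{\eta\Delta/4}$. So some
set of size $s$ fails to expand with probability at most
\[
    \big(2e\Delta\, 8^{\Delta} z^{\eta\Delta - 1}\big)^s
    \le \big(2e\Delta\, 2^{-\Delta}\big)^s z^{\eta\Delta s/4} \le z^{\eta\Delta s/4}.
\]
If $\Delta s \le \sqrt{n}$, this is at most $(2/\sqrt{n})^s$. Otherwise it is at most
$\gamma^{\eta\Delta s/4} \le 2^{-\Delta s}$, and these terms sum to $O(2^{-\sqrt{n}})$. The total failure
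probability is $O(n^{-1/2})$.

\paragraph{Balance.} Fix $X \subseteq [n]$ with $|X| \ge n/(2t)$. Apply Maclaurin's inequality to the
vector whose entries are $1/2$ on $X$ and $1$ elsewhere. It gives
\[
    \Exp\big[2^{-|\bm{V}_i \cap X|}\big] \le \Big(1 - \frac{|X|}{2n}\Big)^{\Delta}
    \le e^{-\Delta/(4t)} \le 2^{-\Delta/(3t)} = 2^{-40\eta\Delta}.
\]
The sum $\bm{Z}_X = \sum_i 2^{-|\bm{V}_i \cap X|}$ has independent terms in $[0, 1]$, so
$\Exp[e^{\bm{Z}_X}] \le e^{2\Exp[\bm{Z}_X]}$. By Markov's inequality,
\[
    \Pr\big[\bm{Z}_X \ge 2m\, 2^{-40\eta\Delta} + n\big] \le e^{-n}.
\]
With probability at least $1 - (2/e)^n$, this event occurs for no $X$ with $|X| \ge n/(2t)$. In that case
every balanced partition satisfies
\[
    \sum_i 2^{-\kappa_i} \le \sum_{a \in [t]} \bm{Z}_{X_a}
    \le t\big(2m\, 2^{-40\eta\Delta} + n\big)
    \le 3t \cdot 2^{(1 - 39\eta)\Delta} r \le 2^{(1 - 35\eta)\Delta} r .
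\]
This is the second condition in \eqref{eq:hyp}. \qed

\section{Proofs of Lemmas~\ref{lm:bns} and~\ref{lm:ptf}}
\label{sec:tools}

\begin{proof}[Proof of Lemma~\ref{lm:bns}]
    It suffices to treat a cylinder function $F$. For $0 \le b \le t$, let
    $K_b = \prod_u H(\bm{y}^u)$, where $u$ ranges over the corners with $u_{b+1} = \dots = u_t = 0$. Thus
    $K_b$ involves two copies of the parts $X_1, \dots, X_b$ and one copy of the others. We show by
    induction on $b$ that
    \[
        |\Exp[HF]|^{2^b} \le \Big|\Exp\Big[K_b \prod_{a > b} \psi_a\Big]\Big|
    \]
    for some functions $\psi_a$ of these copies, where $|\psi_a| \le 1$ and $\psi_a$ does not depend on
    $X_a$.

    For $b = 0$ this is the definition of $F$. For the step, move $\psi_{b+1}$ outside the expectation over
    $X_{b+1}$ and apply the Cauchy--Schwarz inequality. The square of the right-hand side is at most
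    \[
        \Exp \Big|\Exp_{X_{b+1}}\Big[K_b \prod_{a > b+1} \psi_a\Big]\Big|^2 ,
    \]
    where the outer expectation is over all the other variables. Expand the square using a second copy of
    $X_{b+1}$. Since $H$ is real, $K_b$ becomes $K_{b+1}$. Each remaining $\psi_a$ is multiplied by the
    conjugate of its own copy, so it stays bounded by one and independent of $X_a$. Finally,
    $\Exp[K_t] = \boxn{H}^{2^t}$ is the expectation of a square and hence nonnegative, so the case $b = t$
    is the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:ptf}]
    We may assume that $p$ is multilinear, so that it has at most $N = (n + 1)^k$ monomials. Every linear
    threshold function of $N$ Boolean variables has a representation with integer weights and threshold of
    magnitude $2^{O(N \log N)}$ \cite{MTT61}. Apply this with the monomials as variables. We may then
    assume that $p$ has integer coefficients and $|p| < M/2$ on $\ZO^n$, for an integer
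    $M = 2^{O(N \log N)}$.

    The indicator of $p \ge 0$ equals $g(p \bmod M)$, where $g$ is the indicator of an interval in
    $\mathbb{Z}_M$. Summing a geometric series shows that $|\hat{g}(j)| \le 1/(2\min(j, M - j))$ for
    $0 < j < M$. Hence
    \[
        g(p(x)) = \sum_{j = 0}^{M - 1} \hat{g}(j)\, e^{2\pi \mathrm{i}\, j\, p(x)/M},
        \qquad \sum_j |\hat{g}(j)| \le 2 + \ln M = O(N \log N).
    \]
    Since $k < t$, every monomial avoids some part $X_a$. So $p = \sum_a p_a$, where $p_a$ does not depend
    on $X_a$, and each exponential above is a cylinder function. The indicator of $p < 0$ is one minus that
    of $p \ge 0$, so its norm is larger by at most one.
\end{proof}

\end{document}
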